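\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\BB{{\mathcal B}}
\newcommand\KK{{\mathcal K}}
\newcommand\SSS{{\mathcal S}}
\newcommand\TT{{\mathcal T}}
\newcommand\WW{{\mathcal W}}
\newcommand\XX{{\mathcal X}}
\newcommand\one{{\mathbf 1}}
\newcommand\Out{\operatorname{Out}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\pf{\noindent{\bf Proof:} }

\begin{document}

\title{A Combination Theorem for Cubulating Surface-by-Free and Free-by-Free Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take finitely many independent pseudo-Anosov maps of a closed surface, or independent atoroidal fully irreducible automorphisms of a free group. We prove that suitable powers of them define a virtually special extension. Thus the hyperbolic groups of Mosher and of Bestvina, Feighn and Handel are cubulated and linear over $\Z$ when the exponents are sufficiently divisible. We also show that some hypothesis on the monodromy is needed: the fiber of a free-by-free group can have relative property (T).
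\end{abstract}

\maketitle

\begin{center}
AMS subject classification = 20F67 (Primary), 20F65, 57K20 (Secondary)
\end{center}

\tableofcontents

\section{Introduction}

The combination theorem of Bestvina and Feighn \cite{BF}, like its relative version due to Mj and Reeves \cite{MR}, allows the edge groups to be distorted. It is modeled on Thurston's theorem for fibered 3-manifolds, but its conclusion is only coarse. When the edge groups are quasiconvex, the work of Wise \cite{Wis} and Agol \cite{Ago} gives much more: a hyperbolic graph of virtually special groups is virtually special, and so it is cubulated and linear. One would like to know whether this survives distortion.

The basic test cases are the hyperbolic extensions
$$1\to H\to G\to F\to 1$$
in which $F$ is free and $H$ is a surface group or a free group. The first examples with $F$ non-cyclic are due to Mosher \cite{Mos} and to Bestvina, Feighn and Handel \cite{BFH}. They are obtained by raising independent automorphisms to high powers. Manning, Mj and Sageev \cite{MMS} ask whether hyperbolic surface-by-free groups have quasiconvex codimension one subgroups, and whether they are cubulated. We answer both questions for the classical examples, with either kind of fiber.

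\medskip

\noindent{\bf Strong Combination Theorem: Theorem \ref{strong}.}
{\it Let $\phi_1,\dots,\phi_m\in\Out(H)$ be pairwise independent, where either
\begin{enumerate}
\item $H$ is the fundamental group of a closed oriented hyperbolic surface and the $\phi_i$ are pseudo-Anosov, or
\item $H$ is free of finite rank and the $\phi_i$ are atoroidal and fully irreducible.
\end{enumerate}
There is $N\ge1$ such that, for all positive multiples $n_1,\dots,n_m$ of $N$, the extension of $H$ by the free group $\langle\phi_1^{n_1},\dots,\phi_m^{n_m}\rangle$ is hyperbolic and virtually special.}

\medskip

\noindent{\bf Note:} Two elements are {\em independent} if they have no common non-zero powers. Mapping classes preserve orientation. {\em Special} always means compact special.

\medskip

These groups are therefore linear over $\Z$, and their quasiconvex subgroups are separable (Corollary \ref{conseq}). They are amalgams of the groups $H\rtimes_{\phi_i^{n_i}}\Z$ along the exponentially distorted subgroup $H$. Our second result shows that such amalgams can behave in the opposite way if one does not pass to powers.

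\medskip

\noindent{\bf Theorem \ref{relT}.}
{\it Let $H$ be free of finite rank at least $5$, and let $G=H\rtimes F$, where $F$ is a finitely generated free group mapping onto $\Out(H)$. Then the pair $(G,H)$ has relative property (T). In particular $G$ does not have the Haagerup property, and $H$ has bounded orbits whenever $G$ acts on a CAT(0) cube complex.}

\medskip

This gives a negative answer to the question, discussed by Gautero \cite{Gau}, whether all free-by-free groups have the Haagerup property. The groups in Theorem \ref{relT} are not hyperbolic. We do not decide whether {\em every} hyperbolic surface-by-free or free-by-free group is cubulated.

For $m=1$, cubulation is known by work of Dufour \cite{Duf} and of Hagen and Wise \cite{HW}. For $m\geq 2$ the closest result is that of \cite{MMS}. It treats surface fibers when $F$ preserves a tight tree in the curve complex with large subsurface projections, and its examples are made using large powers of Dehn twists. Here the $\phi_i$ are arbitrary, and free fibers are allowed.

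Our walls are made of horizontal and vertical pieces, as in the papers just cited and in Cooper, Long and Reid \cite{CLR}. We borrow the word {\em nucleus} for a horizontal piece from \cite{HW}. When $m\ge2$, at least two nuclei leave a vertical piece on the same side. If they overlap too much, they generate a finite index subgroup of $H$. The new ingredient is a construction of {\em narrow} nuclei. Seen from any one of its boundary components, a narrow nucleus lies close to the ending lamination of one direction in $F$. Nuclei in different directions therefore diverge at once. This produces one quasiconvex wall, and a theorem of Groves and Manning \cite{GM} shows that one is enough.

\section{Extensions and their Boundaries}

We refer to the two possibilities for $H$ as the {\em surface case}, where $H=\pi_1(S)$, and the {\em free case}.

\subsection{Convex Cocompact Extensions}

Call a non-trivial finitely generated free subgroup $F$ of $\Out(H)$ {\bf admissible} if it is convex cocompact in the sense of \cite{FM} (surface case), or if it is purely atoroidal and embeds quasi-isometrically in the free factor complex (free case). Non-trivial finitely generated subgroups of admissible groups are admissible.

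\begin{theorem}\label{known}
\begin{enumerate}
\item \cite{Mos,FM,BFH,DT} If $\phi_1,\dots,\phi_m$ are as in the Introduction, then suitable powers of them freely generate an admissible group.
\item \cite{FM,DT} If $F$ is admissible, then the extension $\Gamma$ of $H$ by $F$ is hyperbolic.
\item \cite{DKL,MRa} In that case, every finitely generated infinite index subgroup of $H$ is quasiconvex in $\Gamma$.
\end{enumerate}
\end{theorem}

Fix an admissible $F$ with basis $t_1,\dots,t_m$, and write $\Gamma=H\rtimes F$. The elements $t_i^{\pm1}$ are called {\bf letters}. Unless stated otherwise, distances are measured in a fixed word metric on $\Gamma$. The group $\Gamma$ is torsion-free and one-ended, so $\partial\Gamma$ is connected. It acts as a convergence group on $\overline\Gamma=\Gamma\cup\partial\Gamma$, and it acts on $\partial H$ through conjugation. By \cite{Mit1}, the inclusion of $H$ extends continuously to a $\Gamma$-equivariant surjection
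$$\pi:\partial H\to\partial\Gamma .$$
For $Y\le H$ we write $\Lambda Y$ for the limit set of $Y$ in $\partial H$. For $1\ne h\in H$ we write $h^\pm$ for the fixed points of $h$ in $\partial H$.

\subsection{Ending Laminations}

Each letter $t$ determines a closed $H$-invariant equivalence relation $\sim_t$ on $\partial H$.

In the surface case, take the attracting geodesic lamination of $t$. It is minimal, it has no isolated leaves, and its complementary regions are ideal polygons. Two points are related if they are the ends of a leaf or are vertices of the same polygon.

In the free case, let $T_t$ be the limit $\R$-tree of $t^{\pm1}$ on which $t$ acts as a contracting homothety. Add to $T_t$ its completion points and its ends, and give the result the topology generated by {\em directions}, that is, components of complements of points. This is a dendrite $Z_t$, and the interior of each of its arcs lies in $T_t$. There is a continuous $\langle H,t\rangle$-equivariant surjection $Q:\partial H\to Z_t$ which is injective over the ends \cite{CHL}. The classes of $\sim_t$ are the fibers of $Q$. The action of $H$ on $T_t$ is free and has finitely many orbits of branch points \cite{GL}. It is mixing \cite{CH}, so every orbit meets every non-degenerate arc.

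The next theorem is Mitra's description of the fibers of $\pi$ \cite{Mit2}, together with the identification of his laminations in \cite{CT,KL,DKT}.

\begin{theorem}\label{fibers}
\begin{enumerate}
\item Every $\sim_t$-class with more than one point is a fiber of $\pi$.
\item Such classes for different letters are disjoint.
\item For $1\neq h\in H$, the singletons $\{h^+\}$ and $\{h^-\}$ are fibers of $\pi$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{periodic}
For each letter $t$ there are $d\geq1$, an element $s\in Ht^d$, a partition $\partial H=P\sqcup D^+\sqcup D^-$ and points $\alpha^\pm\in D^\pm$ with the following properties.
\begin{enumerate}
\item In the surface case, $P$ is the pair of ends of a leaf that bounds no polygon, and $D^\pm$ are the complementary intervals. In the free case, $P=Q^{-1}(z)$ for a point $z\in T_t$ with exactly two directions, and $D^\pm$ are the preimages of these directions.
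\item $s^{-k}\to\alpha^\pm$ uniformly on compact subsets of $D^\pm$, and $\alpha^+\sim_{t^{-1}}\alpha^-$.
\item If $s^{\pm\infty}$ are the fixed points of $s$ in $\partial\Gamma$, then $\pi^{-1}(s^{+\infty})=P$ and $\pi(\alpha^\pm)=s^{-\infty}$.
\end{enumerate}
\end{lemma}

\pf In the surface case, let $s$ be the lift of a power of the pseudo-Anosov map that fixes a regular periodic point and its prongs. Then (1) and (2) are the usual description of its action on the circle \cite{CB}.

In the free case, $T_t$ is the limit tree of a train track map for $t^{-1}$, and legal paths embed in it \cite{BFH}. Let $I\subset T_t$ be the image of an edge. Some iterate of this edge crosses the edge twice in the positive direction. So there are $l\ge1$ and $s_1,s_2\in Ht^l$ that map $I$, preserving orientation, onto subarcs with disjoint interiors. Each positive word $w$ in $s_1,s_2$ has a fixed point $z_w\in I$, and infinitely many points arise in this way.

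Only finitely many $z_w$ are branch points. Indeed, suppose that $z_w=hb$, where $h\in H$ and $b$ is one of finitely many orbit representatives. The stabilizer $E_b$ of $b$ in $\langle H,t\rangle$ is cyclic, and $w\in hE_bh^{-1}$. The line through $1$ that spells $\cdots www\cdots$ is a uniform quasigeodesic, since its image in $F$ is one. Hence $hE_b$ meets a fixed ball, which leaves finitely many possibilities for $hb$.

Choose $s=w$ so that $z=z_w$ is interior to $I$ and is not a branch point. The line $\bigcup_k s^{-k}I$ is the image of a leaf of the attracting lamination of $t^{-1}$. Its ends $\alpha^\pm$ are therefore $\sim_{t^{-1}}$-related. A compact subset of a direction at $z$ lies beyond some point $z'\neq z$ of this line. Its images under $s^{-k}$ thus converge to the end $Q(\alpha^\pm)$, and (2) follows.

In both cases, (2) and north-south dynamics on $\partial\Gamma$ give $\pi(\alpha^\pm)=s^{-\infty}$. They also show that no point of $D^\pm$ maps to $s^{+\infty}$. Since $\pi$ is onto and is constant on $P$, we obtain (3). $\Box$

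\medskip

After passing to powers, we assume that $d$ is the same for all letters. We write $s_t$, $D_t^\pm$, $\alpha_t^\pm$ when the letter matters.

\subsection{Tracks}

We fix one way of cutting $H$ in two. In the free case, choose an edge of the Cayley tree, and put $C=\{1\}$ and $E=\emptyset$. In the surface case, choose a lift to $\mathbb H^2$ of a simple closed geodesic, let $C\cong\Z$ be its stabilizer, and let $E$ be its pair of ends. In both cases $\partial H\setminus E$ is divided into two open {\bf sides} $A$ and $A^*$.

Let $a:H\to\{0,1\}$ be the indicator function of the vertices, or orbit points, on the side of $A$. It is $C$-invariant, and it jumps across finitely many $C$-orbits of edges of the Cayley graph. Moreover $a(x)\to\one_A(\xi)$ as $x\to\xi\notin E$.

\begin{definition}
A {\bf track} is a coset $\sigma=gC$ in $\Gamma$. Its {\bf level} is the image of $g$ in $F$. It carries the function $a_\sigma(x)=a(g^{-1}x)$ on $gH$.
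\end{definition}

The group $C$ acts freely, properly and cocompactly on $\XX=\overline\Gamma\setminus\pi(E)$. Call a subset of $\XX$ {\em $C$-compact} if it is closed and $C$-invariant. For a letter $t$, put
$$\Omega_t=\{\pi(\xi):\ \xi\in A,\ \xi\sim_t\eta\text{ for some }\eta\in A^*\}.$$
The relation $\sim_t$ is closed, and the geodesics from $A$ to $A^*$ meet a fixed compact set modulo $C$. So Theorem \ref{fibers} shows that the $\Omega_t$ are $C$-compact and pairwise disjoint. It also shows that they contain no point $\pi(h^\pm)$ with $1\neq h\in H$.

\begin{lemma}\label{many}
For each letter $t$ there are infinitely many cosets $vC\subset H$ such that $v^{-1}\alpha_t^+$ and $v^{-1}\alpha_t^-$ lie on opposite sides. The corresponding points $v^{-1}s_t^{-\infty}$ lie in distinct $C$-orbits of $\Omega_{t^{-1}}$.
\end{lemma}

\pf Otherwise a ray of the geodesic $(\alpha^+,\alpha^-)$ stays in one complementary region of the $H$-translates of the chosen edge or line. The stabilizer $K$ of this region acts cocompactly on it and has infinite index in $H$. Translating along the ray by $K$ and taking a limit, we find two distinct $\sim_{t^{-1}}$-related points of $\Lambda K$. But $\pi$ is injective on $\Lambda K$, by Theorem \ref{known}(3). The last assertion holds because no non-trivial element of $H$ fixes $s_t^{-\infty}$. $\Box$

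\begin{lemma}\label{broken}
Given finitely many pairwise disjoint $C$-compact sets, there are $R$ and $K$ with the following property. Let $\sigma_i=g_iC$, for $0\le i\le l$, be tracks with $d(\sigma_i,\sigma_{i+1})\ge R$. Suppose that, for $0<i<l$, the cosets $g_i^{-1}\sigma_{i-1}$ and $g_i^{-1}\sigma_{i+1}$ lie in two different given sets. Join a point of $\sigma_0$ to a point of $\sigma_l$ by using shortest geodesics between consecutive tracks, and geodesics between points of one track. Then this path is a $(K,K)$-quasigeodesic. The same holds if $\sigma_0$ is replaced by a single point.
\end{lemma}

\pf Let $u,u'\in\Gamma$ lie in different given sets, and let $x,x'$ be nearest points to them in $C$. We claim that the length of $[u,x]\cup[x,x']\cup[x',u']$ exceeds $d(u,u')$ by a bounded amount. If $d(x,x')$ is large, this follows from quasiconvexity of $C$. Otherwise translate so that $x=1$. Then $u$ and $u'$ lie in disjoint compact subsets of $\overline\Gamma$, so their Gromov product is bounded. This proves the claim. Our path is thus a quasigeodesic with uniform constants on subpaths of length $R$, and the local-to-global principle applies. $\Box$

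\section{Narrow Nuclei}

Throughout this section $t$ is one of $t_1,\dots,t_m$. Let $C^e$ denote the group of $e$-th powers in $C$.

\begin{definition}\label{nucleus}
A {\bf nucleus} of height $n$ and degree $e$ is a triple $(Y,\SSS,\psi)$ as follows.
\begin{enumerate}
\item $Y$ is a finitely generated infinite index subgroup of $H$.
\item $\SSS=\SSS_0\sqcup\SSS_1$ is a union of finitely many $Y$-orbits of tracks. Those in $\SSS_0$ have level $1$, and those in $\SSS_1$ have level $t^n$. The stabilizer in $Y$ of $gC\in\SSS$ is $gC^eg^{-1}$.
\item $\psi:H\to\Z/2$ is $Y$-invariant and is supported on finitely many $Y$-orbits. For $x,y\in H$ we have, modulo $2$,
$$\psi(x)+\psi(y)=\sum_{\sigma\in\SSS_0}\big(a_\sigma(x)+a_\sigma(y)\big)+\sum_{\sigma\in\SSS_1}\big(a_\sigma(xt^n)+a_\sigma(yt^n)\big).$$
\end{enumerate}
Let $N_t$ and $N_{t^{-1}}$ be $C$-invariant neighborhoods of $\Omega_t$ and $\Omega_{t^{-1}}$ in $\XX\setminus C$. The nucleus is {\bf narrow} if, for each $gC\in\SSS_0$ (resp.\ $\SSS_1$), all other members of $\SSS$ lie in $gN_t$ (resp.\ $gN_{t^{-1}}$).
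\end{definition}

The sums in (3) have finitely many non-zero terms. Indeed, the pairs consisting of a track and an edge across which it jumps form finitely many $Y$-orbits, and $Y$ acts freely on edges. We use this observation several times.

\begin{prop}\label{narrow}
Fix $N_t$ and $N_{t^{-1}}$. For every sufficiently large multiple $n$ of $d$, and then for every sufficiently divisible $e$, there is a finite family of narrow nuclei of height $n$ and degree $e$ that has, in total, the same positive number of orbits of tracks at the two levels.
\end{prop}

We begin the proof by choosing, for $u=t^{\pm1}$, a $C$-compact neighborhood $U_u$ of $\Omega_u$ in the interior of $N_u$. We take it so small that $\pi^{-1}(U_u)$ contains neither side. In the surface case we also require that
\begin{equation}\label{ends}
\text{every track with both limit points in $U_u$ lies in $N_u$.}
\end{equation}
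To see that this is possible, suppose that there are tracks $\sigma_r$ whose limit points approach $\Omega_u$ modulo $C$, and points $x_r\in\sigma_r\setminus N_u$. Only finitely many $C$-orbits of tracks come within a given distance of $C$, and no track has a limit point in $\Omega_u$. So $d(\sigma_r,C)\to\infty$. Translate by $C$ and pass to a subsequence so that $x_r\to x\in\XX$. The $\sigma_r$ are uniformly quasiconvex and leave every ball, so their limit points also tend to $x$. Then $x\in\Omega_u$, a contradiction.

\subsection{Shielding a Track}

One side of a track will be a hole in the nucleus. We first cut away most of the other side, using translates of $D^\pm$.

\begin{lemma}\label{shield}
Let $u=t^{\pm1}$ and $B\in\{A,A^*\}$. There are an integer $\kappa$ and a family $\BB$ of sets $hD_u^\pm$, with $h\in H$, that consists of finitely many free $C$-orbits and is such that the function
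$$\theta=\kappa-\one_B-\sum_{D\in\BB}\one_D$$
has the following properties. For $D=hD_u^\pm$, write $p_D=hs_u^{+\infty}$.
\begin{enumerate}
\item $\theta$ takes values in $\{0,1\}$ and vanishes outside $\pi^{-1}(U_u)\cup E$.
\item The points $p_D$ are distinct and lie in $\operatorname{int}U_u\setminus\Omega_u$. On a neighborhood of $\pi^{-1}(p_D)$, the functions $\one_B$ and $\one_{D'}$ for $D'\ne D$ are constant, and $\theta=1-\one_D$.
\item For $q\in\Omega_u$, on a neighborhood of $\pi^{-1}(q)$, all the $\one_D$ are constant and $\theta=1-\one_B$.
\end{enumerate}
In the surface case $\kappa=1$, and the constants in (2) and (3) are zero.
\end{lemma}

\pf Let $B^*$ be the other side, and put $L=B^*\setminus\pi^{-1}(\operatorname{int}U_u)$. This set is compact modulo $C$.

{\em Surface case.} Each component $J$ of $B^*\setminus\pi^{-1}(\Omega_u)$ is the interval behind a side of a polygon that crosses the axis of $C$. These intervals are permuted freely by $C$. The set $L$ meets finitely many orbits of them, and it meets each $J$ in a compact set. By minimality, the leaf spanning $J$ is a limit, from the side of $J$, of translates of the leaf with ends $P$. So some $hD_u^\pm$ contains $L\cap J$ and has closure in $J$. Choose one such interval for each $J$ that meets $L$, equivariantly under $C$. Their closures are disjoint and form a locally finite family in $\partial H\setminus E$. All the assertions follow.

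{\em Free case.} The compact set $Q(L)$ lies in the open subset $Z_u\setminus Q(B)$, and it meets finitely many components of this subset. Let $O$ be one of them. Choose a continuum $L'\subset O$ that contains $Q(L)\cap O$.

For $y\in Z_u\setminus O$, the arc from $L'$ to $y$ contains a translate of $z$ that lies in $O\setminus L'$. The direction at this point that contains $y$ is an open set whose closure misses $L'$. Finitely many such directions cover $Z_u\setminus O$. Any two are nested or have disjoint closures, and we keep the maximal ones. Let $z_1,\dots,z_r$ be their base points, and let $\Delta_i$ be the other direction at $z_i$. Then $M=\bigcap_i\Delta_i$ contains $L'$, has closure in $O$, and satisfies
$$\one_M=\sum_i\one_{\Delta_i}-(r-1).$$
Let $\BB$ consist of the sets $Q^{-1}(\Delta_i)$, for all the components $O$. For the appropriate $\kappa$ we have $\theta=1-\one_B-\sum_M\one_M\circ Q$. The closures of the sets $M$ are disjoint from one another and from $Q(B)$, and the sets $M$ cover $Q(L)$. This gives (1). The points $z_i$ are distinct and lie outside $Q(B)\cup Q(L)$, which gives (2). A fiber over $\Omega_u$ is a fiber of $Q$ over a point of $Q(B)$, which gives (3). $\Box$

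\subsection{Trees of Tracks}

We shall approximate each $D\in\BB$ by a side of a track at the other level. That track needs a shield of its own, and so on. We now arrange this process periodically.

There are four {\bf labels} $\ell=(u,B)$, where $u=t^{\pm1}$ and $B\in\{A,A^*\}$. Let $\BB_\ell$ and $\theta_\ell$ be given by Lemma \ref{shield}. The choice of $U_u$ makes $\BB_\ell$ non-empty. For each $C$-orbit in $\BB_\ell$ we introduce an {\bf arrow} $j$ with tail $\ell$, and we choose a representative $D_j=h_jD_u^{\epsilon_j}$ of the orbit.

By Lemma \ref{many}, we can choose $v_j\in H$ so that $v_j^{-1}\alpha_u^\pm$ lie on opposite sides and the points $q_j=v_j^{-1}s_u^{-\infty}\in\Omega_{u^{-1}}$ lie in distinct $C$-orbits. Let $B_j$ be the side that contains $v_j^{-1}\alpha_u^{\epsilon_j}$. The head of $j$ is the label $(u^{-1},B_j)$.

Choose compact neighborhoods $V_j\subset U_u$ of $p_{D_j}$ and $V_j'\subset U_{u^{-1}}$ of $q_j$. Take them so small that Lemma \ref{shield}(2) and (3) hold on their preimages. We also require the following for each label $\ell$. The sets $\gamma V_j$, for $j$ with tail $\ell$, and $\gamma V'_j$, for $j$ with head $\ell$, are pairwise disjoint as $j$ and $\gamma\in C$ vary.

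Now let $n=kd$, and put $g_j=h_js_u^kv_j\in Hu^n$. For all large $k$, north-south dynamics and Lemma \ref{periodic}(2) give
\begin{align}
&V_j\cup g_jV_j'=\overline\Gamma,\label{pingpong}\\
&g_jB_j\text{ agrees with }D_j\text{ outside }\pi^{-1}(V_j).\label{agree}
\end{align}
Fix such a $k$. Define $\theta'_\ell$ by replacing each $\gamma D_j$ by $\gamma g_jB_j$ in the formula for $\theta_\ell$. By \eqref{agree}, we have $\theta'_\ell=1-\one_{\gamma g_jB_j}$ on $\pi^{-1}(\gamma V_j)$, and $\theta'_\ell=\theta_\ell$ outside these sets. So $\theta'_\ell$ still satisfies Lemma \ref{shield}(1).

Let $\KK$ be the following directed graph. Its vertices are the pairs $w=(gC,(u,B))$, where $g\in H$ if $u=t$ and $g\in Ht^n$ if $u=t^{-1}$. The {\bf hole} of $w$ is $B_w=gB\subset\partial H$. For each arrow $j$ from $\ell$ to $\ell'$, and each $g$ of the appropriate level, there is an edge from $(gC,\ell)$ to $(gg_jC,\ell')$. The group $H$ acts on $\KK$ with four orbits of vertices and finitely many orbits of edges.

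Let $\TT$ be a component of $\KK$, and let $Y_0$ be its stabilizer. Then $Y_0$ is finitely generated, and the tracks of $\TT$ lie within bounded distance of $Y_0$.

\begin{lemma}\label{tree}
\begin{enumerate}
\item $\TT$ is a tree. If $w=(gC,(u,B))$ is a vertex of $\TT$, then the tracks of all other vertices lie in $gU_u$. In particular $Y_0$ has infinite index in $H$.
\item There are a $Y_0$-invariant set $\Xi\subset\partial H$, containing every $h^+\notin\Lambda Y_0$, and a $Y_0$-invariant function $f:\Xi\to\{0,1\}$ such that
$$f(\xi)-f(\eta)=\sum_{w\in\TT}\big(\one_{B_w}(\eta)-\one_{B_w}(\xi)\big).$$
In the surface case, $f=1-\sum_w\one_{B_w}$.
\item For $w$ as in (1), every point outside $g(\pi^{-1}(U_u)\cup E)$ belongs to $\Xi$, and $f$ vanishes there.
\end{enumerate}
\end{lemma}

\pf If $\varepsilon$ is the edge determined by $g$ and $j$, define its {\em shadows} to be $S(w,\varepsilon)=gV_j$ at its tail and $S(w',\varepsilon)=gg_jV'_j$ at its head. The shadows at one vertex are disjoint from one another and from the track of that vertex. By \eqref{pingpong}, the two shadows of an edge cover $\overline\Gamma$. Hence, along a reduced path $w_0,\varepsilon_1,w_1,\varepsilon_2,\dots$, the shadow $S(w_{r-1},\varepsilon_r)$ contains both $S(w_r,\varepsilon_{r+1})$ and the track of $w_r$. This proves (1).

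\smallskip
{\em Claim.} Let $y$ be a vertex, $\varepsilon$ an edge, and $w$ the end of $\varepsilon$ nearer to $y$. Then $\one_{B_y}$ is constant on $\pi^{-1}S(w,\varepsilon)$, unless $y$ is the head of $\varepsilon$.
\smallskip

Let $y,\varepsilon_1,y_1,\varepsilon_2,\dots$ be the reduced path from $y$ whose last edge is $\varepsilon$. If $y$ is the tail of $\varepsilon_1$, then $\one_{B_y}$ is constant on $\pi^{-1}S(y,\varepsilon_1)$ by Lemma \ref{shield}(2). If $y$ is the head of $\varepsilon_1\neq\varepsilon$, then it is constant on $\pi^{-1}S(y_1,\varepsilon_2)$ by \eqref{agree} and Lemma \ref{shield}(2),(3). The Claim follows from the nesting of shadows. In the surface case the constants are zero.

For an edge $\varepsilon$ at $w$, let $w_\varepsilon$ be its other end. Put
$$R_w=\bigcap_{\varepsilon\ni w}S(w_\varepsilon,\varepsilon),\qquad \Xi=\bigcup_w\pi^{-1}(R_w).$$
For $w=(gC,\ell)$, define $f$ on $\pi^{-1}(R_w)$ by
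$$f=\theta'_\ell\circ g^{-1}=\kappa_\ell-\one_{B_w}-\sum_{w\to w'}\one_{B_{w'}}.$$
By the Claim, every $\one_{B_y}$ that does not appear in this formula is constant on $\pi^{-1}(R_w)$. So the identity in (2) holds for $\xi,\eta\in\pi^{-1}(R_w)$.

If $w$ and $w'$ are distinct and not adjacent, then $R_w\cap R_{w'}=\emptyset$. If $\varepsilon$ is an edge from $w$ to $w'$, then $R_w\cap R_{w'}=S(w,\varepsilon)\cap S(w',\varepsilon)$. This set meets $\partial\Gamma$, because $\partial\Gamma$ is connected. Over it, both definitions give $f=1-\one_{B_{w'}}$. So $f$ is well defined, and the identity in (2) follows by passing through these overlaps. Since $R_w$ contains the complement of all the shadows at $w$, we also get (3).

It remains to consider a point $h^+\notin\Xi$. At each vertex $w$ there is then an edge $\varepsilon$ such that $\pi(h^+)$ lies in $S(w,\varepsilon)$ and not in $S(w_\varepsilon,\varepsilon)$. Following these edges gives a reduced ray with $\pi(h^+)\in S(w_r,\varepsilon_{r+1})$ for all $r$. Along a subsequence these shadows are $x_rV$, where $x_r$ lies in the track of $w_r$ and $V$ is a fixed one of the $V_j,V_j'$. The tracks are distinct, so $x_r\to\infty$.

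Fix $x$ in the track of $w_0$. The points $x_r^{-1}x$ lie in the other shadows at the corresponding vertex with track $C$, and the closure of their union misses $V$. By the convergence property, a subsequence of $x_rV$ shrinks to $\lim x_r$, which lies in $\pi(\Lambda Y_0)$. So $\pi(h^+)\in\pi(\Lambda Y_0)$, and Theorem \ref{fibers}(3) gives $h^+\in\Lambda Y_0$. $\Box$

\subsection{Closing Up}

The region where $f=1$ is not yet cocompact. We finish the proof of Proposition \ref{narrow} by capping its ends. Choose one component $\TT$ from each $H$-orbit. Together these contain exactly one orbit of vertices with each label.

\medskip

\noindent{\bf The free case.} For a vertex $w$ with track $\sigma$, let $a_w(x)$ be $a_\sigma(x)$ or $a_\sigma(xt^n)$, according to the level of $\sigma$. Replace this function by its difference from $1$ if the label involves $A^*$. Then $a_w:H\to\{0,1\}$ jumps across finitely many edges and has boundary values $\one_{B_w}$. Define $\hat f:H\to\Z$ by
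$$\hat f(x)-\hat f(y)=\sum_{w\in\TT}\big(a_w(y)-a_w(x)\big).$$
For $R$ large, all jumps occur in the $R$-neighborhood $\widetilde\Delta$ of the convex hull of $Y_0$ in the Cayley tree. We may also assume that $\widetilde\Delta$ contains $g$ or $gt^{-n}$ for each track $\{g\}$ of $\TT$. By Lemma \ref{tree}(2), we can normalize $\hat f$ to have boundary values $f$ on $\Xi\setminus\Lambda Y_0$. Then $\hat f$ is $Y_0$-invariant. It is identically $0$ or identically $1$ on each half-tree that hangs from $\widetilde\Delta$, including its base point.

Let $\Delta$ be the disjoint union of the finite graphs $Y_0\backslash\widetilde\Delta$, for the chosen components. Each hanging half-tree leaves a loose end on $\Delta$. A loose end is incoming or outgoing, is labeled by a generator, and has value $0$ or $1$.

Fix a generator $b$, and sum $\hat f(xb)-\hat f(x)$ over the $b$-edges of $\Delta$. By telescoping, the sum is the number of outgoing $b$-ends of value $1$ minus the number of incoming ones. On the other hand, the sum is zero, because the contributions of the labels $(u,A)$ and $(u,A^*)$ cancel. So we can join the ends of value $1$ in pairs by new edges. Attach hanging trees to the ends of value $0$, and extend $\hat f$ over these trees by zero.

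The result is a cover of the rose. Each of its components has an end of value $0$, by Lemma \ref{tree}(3). So each corresponds to a finitely generated infinite index subgroup $Y$ of $H$. Its universal cover contains disjoint translates of the subtrees $\widetilde\Delta$. Let $\SSS$ consist of the corresponding translates of their tracks, and let $\psi$ be the lift of $\hat f$ modulo $2$. Definition \ref{nucleus}(3) holds edge by edge, since nothing jumps across the new edges.

It remains to check narrowness at a vertex $w=(gC,(u,B))$ of $\TT$. The other tracks of $\TT$ lie in $gU_u$. Any further track of $\SSS$ is $\{x\}$ or $\{xt^n\}$, where $x$ lies in a half-tree of value $1$ that hangs from $\widetilde\Delta$. As $R\to\infty$, these half-trees accumulate only on $\Lambda Y_0$ and on points where $\hat f$ has boundary value $1$. By Lemma \ref{tree}(1),(3), all such points lie in $g\pi^{-1}(U_u)$. By continuity of the Cannon--Thurston extension, the further tracks lie in $gN_u$ when $R$ is large. There are only four orbits of vertices, so one $R$ works for all of them.

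\medskip

\noindent{\bf The surface case.} Identify a track $gC$ with the geodesic of $\mathbb H^2$ whose ends are $gE$. The set $\Xi$ is dense, and $\sum_w\one_{B_w}\le1$ on it. So the holes of $\TT$ are pairwise disjoint intervals, and its tracks are boundary lines of the convex hull of $\Lambda Y_0$.

Let $\Sigma_0$ be the disjoint union of the convex cores of the groups $Y_0$. It is a compact oriented surface with geodesic boundary, immersed locally isometrically in $S$. Its boundary consists of four {\em track curves} and a remainder $\beta$. The track curves with labels $(u,A)$ and $(u,A^*)$ cover the same geodesic once, with opposite orientations. Hence $\beta$ is null-homologous in $S$.

We use the following theorem of Calegari \cite{Cal}: {\em a null-homologous finite sum of oriented closed geodesics in a closed oriented hyperbolic surface virtually bounds a positively immersed compact surface.} It gives an integer $r\geq 1$ and a compact, positively immersed surface $\Sigma_1$ with geodesic boundary such that $\partial\Sigma_1+r\beta=0$. Here a $k$-fold cover of a geodesic counts as $k$ times that geodesic, and reversing orientation changes the sign.

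Consider the components of $\Sigma_1$ and of $r$ copies of $\Sigma_0$. If $e$ is sufficiently divisible, each has a finite cover in which every boundary curve has degree exactly $e$ over the underlying primitive geodesic of $S$. To obtain it, cone off the boundary curves with the required orders and take a surface cover of the resulting orbifold. By taking disjoint copies, we make the total covering degree the same over every component. The boundary curves that are not over track curves can now be paired, so that each pair covers one geodesic with opposite orientations. Glue these pairs, and discard any closed components.

The resulting surface has geodesic boundary and is locally isometric to $S$. Its boundary curves lie over track curves, with equally many at each level. For each component, let $Y\le H$ be its fundamental group, and let $\SSS$ be the set of boundary lines of its convex universal cover.

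The equation in Definition \ref{nucleus}(3) defines $\psi$ up to a constant. Each point of $\partial H\setminus\Lambda Y$ lies behind exactly one line of $\SSS$. So we can normalize $\psi$ to vanish near all such points, and it is then $Y$-invariant. Suppose that its support contained points arbitrarily far from $Y$ in $H$. After translation by $Y$, they would accumulate outside $\Lambda Y$, which is impossible. So the support is a finite union of orbits.

Finally, each $gC\in\SSS$ is a track of a translate of some $\TT$, all of whose tracks are in $\SSS$. The ends of any other member of $\SSS$ avoid $gE$ and the holes of this translate. By Lemma \ref{tree}(2),(3), they lie in $g\pi^{-1}(U_u)$. Narrowness now follows from \eqref{ends}. This proves Proposition \ref{narrow}. $\Box$

\section{The Combination Theorem}

\subsection{Weak Combination Theorem}

Recall that a subgroup $W$ of a finitely generated group has {\bf codimension one} if its Schreier graph has more than one end.

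\begin{theorem}{\bf Weak Combination Theorem.}\label{weak}
Let $F=\langle t_1,\dots,t_m\rangle$ be admissible. If $n_1,\dots,n_m$ are sufficiently large multiples of $d$, then $G=\langle H,t_1^{n_1},\dots,t_m^{n_m}\rangle$ has a quasiconvex subgroup of codimension one.
\end{theorem}

\pf Choose $h\in H$ with $h^+\in A$ and $h^-\in A^*$. Let $N_0$ be the $C$-orbit of the closure of $\langle h\rangle$ in $\overline\Gamma$. It is $C$-compact and misses every $\Omega_t$. Choose $C$-compact neighborhoods $N_t$ of the $\Omega_t$ that are disjoint from one another and from $N_0$. Let $R$ and $K$ be given by Lemma \ref{broken}. Then shrink the $N_t$ so that they miss the $R'$-neighborhood of $C$. Here $R'\ge R$ is a constant, independent of the $n_i$, that will be specified below.

\smallskip

{\em The subgroup.} Apply Proposition \ref{narrow} to each $t_i$, with height $n_i$ and a common degree $e$. By repeating the families, we may assume that each has the same number $M$ of orbits of tracks at each level. Index the lower orbits of the $i$-th family by pairs $(t_i,j)$, and its upper orbits by pairs $(t_i^{-1},j)$, where $1\le j\le M$. Choose a representative $g_{t,j}C$ of the orbit $(t,j)$.

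Form a bipartite graph with a left action of $G$. Its {\em track vertices} are the pairs $(gC^e,j)$ with $g\in G$, and the track of such a vertex is $gC$. Its {\em nucleus vertices} are the cosets $gY$, with one copy of $G/Y$ for each member of the families. If the orbit $(t,j)$ belongs to $(Y,\SSS,\psi)$, join $gY$ to $(gg_{t,j}C^e,j)$ for every $g\in G$.

By Definition \ref{nucleus}(2), the neighbors of $gY$ correspond bijectively to the tracks of $g\SSS$, and a track vertex has exactly one neighbor for each letter. Let $\WW$ be the component of $(C^e,1)$, and let $W\le G$ be its stabilizer. Then $W$ has finitely many orbits on $\WW$ and contains the stabilizers of its vertices. So all tracks and cosets $gY$ of $\WW$ lie within bounded distance of $W$.

By narrowness, the tracks along any reduced path in $\WW$ satisfy the hypotheses of Lemma \ref{broken}. Thus $1$ is joined to any element of $W$ by a $(K,K)$-quasigeodesic. Each segment of this path has both ends on one track, or both ends near one coset $gY$. The groups $C$ and $Y$ are quasiconvex in $\Gamma$, by Theorem \ref{known}(3). So the path stays within bounded distance of $W$. Hence $W$ is quasiconvex in $\Gamma$. It is therefore undistorted, and so quasiconvex, in the hyperbolic group $G$.

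\smallskip

{\em The wall.} Take the Cayley graph of $G$ with respect to the generators of $H$ and the elements $T_i=t_i^{n_i}$. Define a $\Z/2$-valued cochain $\omega$ as follows. On an edge $(x,y)$ within a coset of $H$, sum $a_\sigma(x)+a_\sigma(y)$ over the track vertices of $\WW$ in that coset. On an edge $(x,xT_i)$, sum $\psi(g^{-1}x)$ over the nucleus vertices $gY\subset xH$ of $\WW$ that belong to the $i$-th family. These sums are finite. The cochain $\omega$ is $W$-invariant and is supported on finitely many $W$-orbits of edges.

It clearly vanishes on loops within a coset of $H$. Consider a loop that runs from $x$ to $y$ in $xH$, passes to $yT_i$, runs to $xT_i$ within $xT_iH$, and returns to $x$. Every track vertex in $xH$ or $xT_iH$ is adjacent to exactly one nucleus vertex of the $i$-th family in $xH$. So Definition \ref{nucleus}(3), summed over these nuclei, shows that $\omega$ vanishes on the loop. Loops of these two kinds include the relators of $G$. Hence $\omega$ is the coboundary of a function $\chi:G\to\Z/2$. This function is invariant under a subgroup $W^+$ of index at most two in $W$.

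\smallskip

{\em Both sides are deep.} Let $\sigma$ be the track of a vertex of $\WW$ other than $(C^e,1)$. When $|k|$ is large, Lemma \ref{broken} applies to the sequence that starts at the point $h^k$, passes to $C$, and follows a reduced path to $\sigma$. For the finitely many other $k$, apply it to the sequence that starts at $C$. We obtain
$$d(h^k,\sigma)\ge \frac{d(h^k,C)+R'}{K}-K'$$
for all $k$, with $K'$ independent of $R'$ and of the $n_i$.

Join the successive powers of $h$ by translates of a fixed path in $H$. The edges across which $a_\sigma$ jumps lie uniformly close to $\sigma$. Choose $R'$ so large that none of them lies on this path. Then, for large $k$,
$$\chi(h^k)+\chi(h^{-k})=a(h^k)+a(h^{-k})=1 .$$
Every element of $W$ lies on a track of $\WW$, so the same estimate shows that $d(h^k,W)\to\infty$ as $|k|\to\infty$. Thus $\chi$ divides the Schreier graph of $W^+$ into two infinite sets that are joined by finitely many edges. $\Box$

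\subsection{Strong Combination Theorem}

We use three results.
\begin{itemize}
\item (Sageev \cite{Sag1,Sag2}.) A hyperbolic group with a quasiconvex codimension one subgroup acts cocompactly on a CAT(0) cube complex, with unbounded orbits and quasiconvex hyperplane stabilizers.
\item (Groves--Manning \cite[Theorems A and D]{GM}.) For such an action, all cell stabilizers are quasiconvex. If they are virtually special, then so is the group.
\item (Wise \cite[Theorem 13.3]{Wis}.) A hyperbolic group with a quasiconvex hierarchy is virtually special. This applies to a finite graph of finitely generated free groups whose edge groups are quasiconvex in the whole group.
\end{itemize}

\begin{prop}\label{one}
Let $G$ be the extension of $H$ by an admissible group. If $G$ has a quasiconvex subgroup of codimension one, then $G$ is virtually special.
\end{prop}

\pf Let $V$ be a cell stabilizer in Sageev's cube complex. It suffices to show that $V$ is virtually special. It is quasiconvex, and it has infinite index because the orbits are unbounded. So its limit set is a proper subset of $\partial G$. As $H$ is normal, it follows that $V\cap H$ has infinite index in $H$.

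Realize the homomorphism $V\to G/H$ by a map from a finite presentation complex of $V$ to a rose. Make this map transverse to the midpoints of the edges, and cut along their preimages. This expresses $V$ as a finite graph of groups. The vertex and edge groups are the images in $V$ of the fundamental groups of compact pieces, and they map trivially to $G/H$. So they are finitely generated subgroups of $V\cap H$. They are therefore free, and they are quasiconvex by Theorem \ref{known}(3). Wise's theorem now applies. $\Box$

\begin{theorem}{\bf Strong Combination Theorem.}\label{strong}
Let $\phi_1,\dots,\phi_m\in\Out(H)$ be pairwise independent elements that are pseudo-Anosov (surface case), or atoroidal and fully irreducible (free case). There is $N\ge1$ such that, for all positive multiples $n_1,\dots,n_m$ of $N$, the extension of $H$ by the free group $\langle\phi_1^{n_1},\dots,\phi_m^{n_m}\rangle$ is hyperbolic and virtually special.
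\end{theorem}

\pf By Theorem \ref{known}(1), there are powers $t_i$ of the $\phi_i$ that freely generate an admissible group. Further powers of the $t_i$ also do so, and they give hyperbolic extensions. Apply Theorem \ref{weak} and Proposition \ref{one}. $\Box$

\subsection{An Obstruction}

A pair $(G,H)$ has {\bf relative property (T)} if every unitary representation of $G$ with almost invariant vectors has a non-zero $H$-invariant vector. When $H$ is abelian and $G=H\rtimes F$, this is known to depend only on the image of $F$ in $\Aut(H)$; see \cite{CoT}. We use the standard form of a von Neumann algebra to apply the same principle to a free group $H$.

\begin{theorem}\label{relT}
Let $H$ be free of finite rank $r\ge5$, and let $G=H\rtimes F$, where $F$ is a finitely generated free group mapping onto $\Out(H)$. Then $(G,H)$ has relative property (T). In particular $G$ does not have the Haagerup property, and $H$ has bounded orbits whenever $G$ acts on a CAT(0) cube complex.
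\end{theorem}

\pf Let $\rho$ be a unitary representation of $G$ with a sequence of almost invariant unit vectors. Let $M=\rho(H)''$, and let $\omega_k$ be the states on $M$ defined by these vectors. Conjugation maps $G$ onto $\Aut(H)$. Its kernel commutes with $H$, so the action of $G$ on $M$ factors through $\Aut(H)$. We have $\|\omega_k\circ\phi-\omega_k\|\to0$ for each $\phi\in\Aut(H)$, and $\omega_k(\rho(x))\to1$ for each $x\in H$.

Represent $M$ in standard form \cite{Haa}. Each normal state $\omega$ is then given by a canonical unit vector $\eta_\omega$, and $\|\eta_\omega-\eta_{\omega'}\|^2\le\|\omega-\omega'\|$. There is also a unitary representation $u$ of $\Aut(M)$ with $u_\phi yu_\phi^*=\phi(y)$ and $u_\phi\eta_\omega=\eta_{\omega\circ\phi^{-1}}$. So the vectors $\eta_{\omega_k}$ are almost invariant under $\Aut(H)$.

This group has property (T) \cite{KNO,KKN}. Hence the distance from $\eta_{\omega_k}$ to the invariant vectors tends to zero. Let $x_1,\dots,x_r$ be a basis of $H$. We obtain an $\Aut(H)$-invariant unit vector $\zeta$ with $\|\rho(x_1)\zeta-\zeta\|\le\frac14$.

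The normal state $\tau(y)=\langle y\zeta,\zeta\rangle$ is $\Aut(H)$-invariant. Invariance under inner automorphisms makes it a trace. Invariance under all automorphisms shows that every primitive element moves $\zeta$ by at most $\frac14$. For $i=1,2$, let $H_i$ be generated by the basis elements other than $x_i$. If $w\in H_i$, then $x_iw$ is primitive, so $w$ moves $\zeta$ by at most $\frac12$. Therefore the projection $p_i\in M$ onto the $H_i$-invariant vectors satisfies $\tau(1-p_i)\le\frac14$. Since $\tau$ is a trace,
$$\tau(1-p_1\wedge p_2)\le\tau(1-p_1)+\tau(1-p_2)\le\tfrac12 .$$
So $p_1\wedge p_2\neq0$. As $H_1$ and $H_2$ generate $H$, the representation $\rho$ has a non-zero $H$-invariant vector.

The remaining assertions hold because relative property (T) forces every conditionally negative definite function on $G$ to be bounded on $H$. Combinatorial displacement in a CAT(0) cube complex is such a function. $\Box$

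\subsection{Consequences and Problems}

\begin{cor}\label{conseq}
Let $G$ be one of the groups in Theorem \ref{strong}.
\begin{enumerate}
\item $G$ acts properly and cocompactly on a CAT(0) cube complex.
\item $G$ is linear over $\Z$, and its quasiconvex subgroups are separable.
\item For each $1\ne h\in H$, some finite index subgroup of $G$ has a homomorphism to $\Z$ that is non-zero on a power of $h$.
\item Some finite index subgroup of $G$ maps onto $\Z$ with finitely generated kernel.
\end{enumerate}
\end{cor}

\pf Items (1)--(3) hold for all torsion-free virtually special hyperbolic groups \cite{HaW,Wis}. The first $L^2$-Betti number of $G$ vanishes, since $H$ is infinite, finitely generated, normal and of infinite index. So (4) follows from Kielak's theorem \cite{Kie}. $\Box$

\medskip

In the surface case, (3) has the following consequence. Given independent pseudo-Anosov maps, the group generated by suitable powers of them virtually fixes a non-zero class in the first cohomology of a finite cover of $S$.

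\medskip

\noindent{\bf 1) Arbitrary admissible groups.} By Proposition \ref{one}, an extension by an admissible group is virtually special as soon as it has one quasiconvex codimension one subgroup. Our construction of that subgroup needs a long unbranched interval between the branchings of $F$, in order to obtain \eqref{pingpong} and \eqref{agree}. Theorem \ref{relT} suggests that this may be a real restriction. Can the fiber of a {\em hyperbolic} free-by-free group have relative property (T)?

\smallskip

\noindent{\bf 2) Punctured surfaces.} Mj and Reeves \cite{MR} show that the analogous extensions of punctured surface groups are hyperbolic relative to subgroups of the form $\Z\times F$. Our proof does not cover them, since the ending laminations for different letters share the parabolic points. Are these groups virtually special for suitable exponents?

\end{document}
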